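# Parallel spinors and the uniqueness of the Ricci flow

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $(M^n,g_0)$, $n\ge2$, be a connected complete Riemannian manifold. We study the Ricci flow

$$\frac{\partial}{\partial t}g=-2\,\mathrm{Ric},\qquad g(0)=g_0. \tag{0.1}$$

A solution is called *complete* if it is smooth on $M\times[0,T]$ and every $g(t)$ is complete. The strong uniqueness problem asks when (0.1) has at most one complete solution, with nothing assumed about curvature at infinity. Its most basic case is the following question: if $g_0$ is Ricci flat, must a complete solution be constant in time?

Uniqueness among solutions of bounded curvature is due to Chen and Zhu [C-Z]; see also Kotschwar [K]. Lee [L] extended it to solutions with $|\mathrm{Rm}|\le \alpha/t$. Strong uniqueness was first studied by Chen [C], who proved it for Euclidean three-space and other nonnegatively curved three-manifolds. Topping [T1] proved it for all surfaces. Recently Huang and Peng [H-P1-2] removed the curvature assumption from Perelman's pseudolocality theorem. Combining this with [L], they obtained strong uniqueness and stationarity theorems in all dimensions. In particular, they showed that flat metrics do not move, which answers a question of Chen.

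The strong uniqueness theorems of [C, L, H-P1] proceed by showing that the solution has bounded curvature at positive times. If $g_0$ is Ricci flat with unbounded curvature, even the constant solution fails to have this property. Such metrics exist already among Calabi-Yau surfaces [A-K-L]. For a Calabi-Yau initial metric, uniqueness among *Kähler* solutions follows from [H-P3]. However, the theorems which guarantee that a solution of (0.1) remains Kähler again require curvature assumptions; see [H-T].

In this paper we answer the question for all Calabi-Yau, $G_2$ and $\mathrm{Spin}(7)$ metrics. There is no condition on the curvature, volume or injectivity radius of either $g_0$ or $g(t)$.

**Theorem 3.2.** *Let $(M^n,g_0)$ be complete, and let $g(t)$ be any complete solution of (0.1).*

*(i) If the universal cover of $(M,g_0)$ is spin and has a nonzero parallel spinor, then $g(t)=g_0$ for all $t$. In particular, this holds if $g_0$ is Ricci flat and Kähler, or has holonomy in $G_2$ or $\mathrm{Spin}(7)$.*

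*(ii) If the universal cover is spin and has a nonzero imaginary Killing spinor, so that $\mathrm{Ric}(g_0)=\lambda g_0$ with $\lambda<0$, then $g(t)=(1-2\lambda t)g_0$.*

We make no claim about Ricci flat metrics of generic holonomy.

The proof also applies to singular initial data. A conjecture of Ilmanen, discussed in [H-H-S], relates Ricci flows coming out of a Ricci flat cone to a failure of the positive mass theorem. Lopez and Ozuch [L-O] proved rigidity results of this kind for spin ALE expanding solitons. Theorem 3.3 shows that a non-Euclidean cone with a parallel spinor cannot be smoothed by a complete Ricci flow which extends its spin structure and has scalar curvature bounded below. The flow need not be self-similar or satisfy any other curvature bound.

Our method comes from the work of Ni and Tam [N-T] on plurisubharmonic functions. They deform a function $u$ by the heat equation of the evolving metric, observe that its complex Hessian solves the Lichnerowicz heat equation, and integrate a Li-Yau-Hamilton (LYH) inequality for $u_t$. We use this scheme twice.

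First we deform a spinor by $\partial_t\psi=\Delta\psi$. Its covariant derivative solves a Lichnerowicz type heat equation, which can be written as

$$\frac{\partial}{\partial t}\nabla\psi=-D^2\nabla\psi+\frac R4\nabla\psi. \tag{0.2}$$

Here $D$ is the Dirac operator twisted by $TM$, and $R$ is the scalar curvature. On a closed manifold it follows that

$$\frac d{dt}\int|\nabla\psi|^2dV_t=-2\int|D\nabla\psi|^2dV_t-\frac12\int R|\nabla\psi|^2dV_t. \tag{0.3}$$

The full curvature tensor does not appear. The same twisted Dirac operator underlies the linear stability theorems of Wang [W2] and Dai-Wang-Wei [D-W-W]. The energy $\int|\nabla\psi|^2$ was studied in [A-W-W], and Baldauf and Ozuch [B-O] studied a weighted version along the Ricci flow for spinors solving an elliptic equation.

To localize (0.3), we need an exhaustion function whose time derivative can be absorbed by the last term. For this we deform truncated distance functions by the heat equation and prove the LYH inequality

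$$u_t^2\le\big(1-|\nabla u|^2\big)\Big(2R+\frac{4n}t\Big)$$

when $R\ge0$ and $|\nabla u|\le1$. The combination of $\Delta u$, $|\nabla u|^2$ and $R$ in its proof follows an estimate of Bamler and Zhang [B-Z] on closed manifolds.

The LYH inequality and the exhaustion function occupy §1. Spinors are deformed in §2, and the uniqueness theorems are proved in §3.

## §1 A Li-Yau-Hamilton inequality and an exhaustion function

To allow singular initial data, we assume in §1 and §2 only that $g(t)$, $0<t\le T$, is a smooth Ricci flow on a connected manifold $M^n$ such that:

(i) every $g(t)$ is complete;

(ii) $R\ge-K$ for some constant $K\ge0$;

(iii) on a neighborhood of some point $o$, the flow extends smoothly to a metric at $t=0$.

We write $\Box=\partial_t-\Delta$ and $d(x,t)=d_{g(t)}(o,x)$.

**Lemma 1.1.** *The function $d$ is continuous, and it is proper on $M\times[s,T]$ for each $s>0$. There is a constant $C_0\ge0$ such that*

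$$\rho=\sqrt{1+d^2}+C_0t$$

*has the following property. Near each point of $M\times(0,T]$ there is a smooth function $\bar\rho\ge\rho$ which satisfies $\bar\rho=\rho$, $|\nabla\bar\rho|\le1$ and $\Box\bar\rho\ge0$ at that point.*

*Proof.* Fix $t_0$ and $L$. The closed ball $\bar B_{t_0}(o,4L)$ is compact, so $g(t)\to g(t_0)$ uniformly on it as $t\to t_0$. For $t$ near $t_0$, every curve from $o$ of $g(t)$-length at most $L$ therefore stays in this ball. This gives continuity and properness.

By (iii), there is $r_0>0$ such that, on $\{d\le 2r_0\}$, we have $\mathrm{Ric}\le(n-1)r_0^{-2}$ and $d^2$ is smooth with bounded derivatives. Where $d>r_0$, Perelman's estimate [P, Lemma 8.3(a)] gives

$$\Box d\ge-\tfrac53(n-1)r_0^{-1}$$

in the barrier sense. The upper barrier is the $g(t)$-length of a variation of a minimal geodesic, and it has unit gradient at the point of contact. The first two derivatives of $\sqrt{1+r^2}$ lie in $[0,1]$ for $r\ge0$, so any sufficiently large $C_0$ works. ∎

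The next maximum principle needs no growth condition. The localization is of the kind used in [C].

**Lemma 1.2.** *Let $0<s<T$ and $c>0$. Let $Z$ be smooth on $M\times[s,T]$, with $\Box Z\le-cZ^2$ wherever $Z>0$. Then $Z\le\frac1{c(t-s)}$. If also $Z(\cdot,s)\le0$, then $Z\le0$.*

*Proof.* Take $\theta=1$ for the first assertion and $\theta=0$ for the second. On the relatively compact set $\{\rho<L,\ t>s\}$, put

$$B=\frac{\theta}{c(t-s)}+\frac6{c(L-\rho)^2}.$$

If $Z-B$ is positive somewhere, it attains a positive maximum in this set. Define $\bar B$ by replacing $\rho$ with the barrier $\bar\rho$ at the maximum point. Then $Z-\bar B$ has a local maximum there, and

$$0\le\Box(Z-\bar B)\le-cZ^2+\frac\theta{c(t-s)^2}+\frac{36}{c(L-\rho)^4}\le-cZ^2+cB^2<0.$$

This is impossible, so $Z\le B$. Now let $L\to\infty$. ∎

For a solution of $\Box u=0$, the standard evolution equations are

$$\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad \Box u_t=2\langle\mathrm{Ric},\nabla^2u\rangle,\qquad\Box R=2|\mathrm{Ric}|^2. \tag{1.1}$$

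**Lemma 1.3.** *Let $0<s<T$. Let $v\in C_c^\infty(M)$ satisfy $|\nabla v|_{g(s)}\le1$ and $v\le\rho(\cdot,s)$. Then there is a smooth solution of $\Box u=0$ on $M\times[s,T]$ with $u(\cdot,s)=v$, $|\nabla u|\le1$ and $u\le\rho$.*

*Proof.* Solving Dirichlet problems on an exhaustion of $M$ gives a solution with $|u|\le m=\sup|v|$. Let $G=|\nabla u|^2$ and $A>8m^2$. By (1.1),

$$\Box\big[(A+u^2)G\big]\le-2A|\nabla^2u|^2-2G^2+8mG|\nabla^2u|\le-G^2.$$

Hence the second part of Lemma 1.2 applies to $Z=(A+u^2)G-(A+m^2)$, with $c=(A+m^2)^{-2}$. It gives $G\le1+m^2/A$. Letting $A\to\infty$, we get $G\le1$.

Since $u$ is bounded and $\rho$ is proper, a positive supremum of $u-\rho-\epsilon(t-s)$ would be attained at a point with $t>s$. At that point $0\le\Box\big(u-\bar\rho-\epsilon(t-s)\big)\le-\epsilon$. This is impossible for $\epsilon>0$, so $u\le\rho$. ∎

We can now prove the LYH inequality.

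**Theorem 1.1.** *Let $0<s<T$, and let $u$ be a smooth solution of $\Box u=0$ on $M\times[s,T]$ with $|\nabla u|\le1$. Then $w=u_t$ satisfies*

$$w^2\le\big(1-|\nabla u|^2\big)\Big(2(R+K)+\frac{4n}{t-s}\Big). \tag{1.2}$$

*Proof.* For a constant $b>0$ and either choice of sign, let

$$Z=\pm w-b\big(1-|\nabla u|^2\big)-\frac{R+K}{2b}.$$

By (1.1) and $w=\Delta u$,

$$\Box Z\le2|\mathrm{Ric}||\nabla^2u|-2b|\nabla^2u|^2-\frac1b|\mathrm{Ric}|^2\le-b|\nabla^2u|^2\le-\frac bnw^2.$$

Since $Z\le|w|$, Lemma 1.2 applies with $c=b/n$. Therefore

$$|w|\le b\big(1-|\nabla u|^2\big)+\frac1b\Big(\frac{R+K}2+\frac n{t-s}\Big).$$

This holds at every point for every $b>0$. Taking the infimum over $b$ gives (1.2). ∎

Integrating (1.2) along curves produces the exhaustion function.

**Proposition 1.1.** *Let $q=\sqrt{2(R+K)}$. There are a locally Lipschitz function $f\ge0$ on $M\times(0,T]$ and a constant $C_1$ such that*

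$$|f-d|\le C_1 \tag{1.3}$$

*and, almost everywhere,*

$$|\nabla f|\le1,\qquad\partial_tf\ge-q. \tag{1.4}$$

*Proof.* Consider piecewise smooth curves $\gamma(\sigma)=(x(\sigma),t(\sigma))$ in space-time with $t'\ge0$. Set

$$\ell(\gamma)=\int\big(|x'|_{g(t)}+q(x,t)\,t'\big)\,d\sigma.$$

Let $f(y,s)$ be the infimum of $\ell$ over such curves from $(y,s)$ to $(o,T)$. Concatenating curves gives

$$|f(y,s)-f(y',s)|\le d_{g(s)}(y,y'),\qquad f(y,s)\le f(y,s')+\int_s^{s'}q(y,t)\,dt\quad(s<s'). \tag{1.5}$$

In particular, $f\le d+\int_0^Tq(o,t)\,dt$, and this integral is finite by (iii).

For the lower bound, note that $f=d$ at time $T$, and fix $(y,s)$ with $s<T$. The function $\big(d(y,s)-d_{g(s)}(y,\cdot)\big)_+$ is 1-Lipschitz, has compact support, and is strictly less than $\rho(\cdot,s)$. Smoothing it, we obtain $v$ as in Lemma 1.3 with $v(y)\ge d(y,s)-1$. Let $u$ be the solution given by that lemma. By (1.2),

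$$|u_t|\le q+2\sqrt{n/(t-s)}.$$

Hence, for any admissible curve $\gamma$ from $(y,s)$ to $(o,T)$,

$$d(y,s)-1\le u(y,s)\le u(o,T)+\ell(\gamma)+4\sqrt{nT}.$$

Since $u(o,T)\le\rho(o,T)=1+C_0T$, we obtain (1.3).

It remains to bound $f(y,s')-f(y,s)$ from above when $s<s'$ and both points lie in a given compact set. Let $\gamma$ run from $(y,s)$ to $(o,T)$ with $\ell(\gamma)\le f(y,s)+1$. Along $\gamma$ we have $f\le\ell(\gamma)$. By (1.3) and Lemma 1.1, $\gamma$ stays in a fixed compact set.

Replacing $t(\sigma)$ by $\max\{t(\sigma),s'\}$ gives a curve starting at $(y,s')$. The term of $\ell$ involving $q$ does not increase. The other term increases by a factor of at most $e^{C(s'-s)}$, where $C$ depends only on the compact set. Thus $f(y,s')\le e^{C(s'-s)}f(y,s)$. Together with (1.5), this shows that $f$ is locally Lipschitz and satisfies (1.4). ∎

We shall use $f$ in the following way. Let $\phi\ge0$ be smooth and nonincreasing, and put $\zeta=\phi(f)$. Then, almost everywhere,

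$$|\nabla\zeta|\le|\phi'(f)|,\qquad \partial_t\zeta^2\le2\zeta|\phi'(f)|\,q\le\frac{R+K}2\zeta^2+4\phi'(f)^2. \tag{1.6}$$

## §2 Deforming spinors

We keep assumptions (i)-(iii) and suppose in addition that $M$ is spin. Orthonormal frames are evolved by $\partial_te_i=\mathrm{Ric}(e_i)$, as in Uhlenbeck's trick. This identifies the complex spinor bundles of all the metrics $g(t)$ with one bundle $S$. Its Hermitian metric and Clifford multiplication by $e_i$ are independent of $t$. We write $\langle\cdot,\cdot\rangle$ for the real part of the metric and sum over repeated indices.

Our conventions are $e_ie_j+e_je_i=-2\delta_{ij}$, $R_{ijkl}=g(R(e_i,e_j)e_k,e_l)$ and $R_{jk}=R_{ijki}$. The connection on $S$ and its curvature are

$$\nabla_X=X+\tfrac14g(\nabla_Xe_k,e_l)e_ke_l,\qquad\Omega_{ij}=\tfrac14R_{ijkl}e_ke_l.$$

The first Bianchi identity gives

$$e_j\Omega_{ji}=\Omega_{ij}e_j=\tfrac12R_{ij}e_j. \tag{2.1}$$

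Sections of $S\otimes TM$ are written $\Psi=\Psi_i\otimes e_i$, and $\partial_t$ acts on the components $\Psi_i$. We write $D=e_j\nabla_j$ for the Dirac operator on both $S$ and $S\otimes TM$, with Clifford multiplication acting on the factor $S$. The twisted Lichnerowicz formula [L-M, Theorem II.8.17] reads

$$(D^2\Psi)_i=-(\Delta\Psi)_i+\frac R4\Psi_i+\frac12R_{klji}e_ke_l\Psi_j=-(\Delta\Psi)_i+\frac R4\Psi_i-2\Omega_{ij}\Psi_j.$$

Consequently the operator

$$\mathcal L=\partial_t+D^2-\frac R4$$

is a Lichnerowicz type heat operator:

$$(\mathcal L\Psi)_i=(\Box\Psi)_i-2\Omega_{ij}\Psi_j. \tag{2.2}$$

**Lemma 2.1.** *For any time-dependent spinor $\psi$, we have $\mathcal L\nabla\psi=\nabla\Box\psi$.*

*Proof.* Under the Ricci flow,

$$g\big((\partial_t\nabla)_XY,Z\big)=-\nabla_X\mathrm{Ric}(Y,Z)-\nabla_Y\mathrm{Ric}(X,Z)+\nabla_Z\mathrm{Ric}(X,Y).$$

For $X$ independent of time, it follows that

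$$\partial_t\,g(\nabla_Xe_k,e_l)=\nabla_l\mathrm{Ric}(X,e_k)-\nabla_k\mathrm{Ric}(X,e_l).$$

The second Bianchi identity gives $\nabla_lR_{ik}-\nabla_kR_{il}=\nabla_jR_{jikl}$. Taking the motion of $e_i$ into account, we find

$$\partial_t\nabla_i\psi=\nabla_i\partial_t\psi+R_{ij}\nabla_j\psi+(\nabla_j\Omega_{ji})\psi.$$

On the other hand, commuting derivatives gives

$$\Delta\nabla_i\psi=\nabla_j\big(\nabla_i\nabla_j\psi+\Omega_{ji}\psi\big)=\nabla_i\Delta\psi+R_{ij}\nabla_j\psi+(\nabla_j\Omega_{ji})\psi+2\Omega_{ji}\nabla_j\psi.$$

Subtract the two identities and use (2.2). ∎

To include Killing spinors, fix $\mu_0\in\sqrt{-1}\,\mathbb R$ and put

$$\mu(t)=\mu_0\big(1-8(n-1)\mu_0^2t\big)^{-1/2}.$$

Then $\mu'=4(n-1)\mu^3$ and $|\mu|\le|\mu_0|$. Parallel spinors correspond to $\mu_0=0$. We deform $\psi$ by

$$\partial_t\psi=\Delta\psi+2\mu D\psi. \tag{2.3}$$

Define $(\iota\psi)_i=e_i\psi$ and $\operatorname{tr}\Psi=e_i\Psi_i$, and set

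$$\Phi=\nabla\psi-\mu\,\iota\psi.$$

Thus $\Phi=0$ exactly when $\psi$ is a Killing spinor with constant $\mu$.

**Lemma 2.2.** *If $\psi$ solves (2.3), then*

$$\mathcal L\Phi=2\mu D\Phi-4\mu^2(\Phi+\iota\operatorname{tr}\Phi). \tag{2.4}$$

*Proof.* By (2.1) and (2.2),

$$(\mathcal L\iota\psi)_i=e_i\Box\psi-R_{ij}e_j\psi,\qquad(D\nabla\psi)_i=\nabla_iD\psi+\tfrac12R_{ij}e_j\psi.$$

Using Lemma 2.1 and $\Box\psi=2\mu D\psi$, we get

$$\begin{aligned}\mathcal L\Phi&=2\mu\nabla D\psi-\mu'\iota\psi-2\mu^2\iota D\psi+2\mu(D\nabla\psi-\nabla D\psi)\\&=2\mu D\nabla\psi-2\mu^2\iota D\psi-\mu'\iota\psi.\end{aligned}$$

The Clifford relation gives $D\iota\psi=-\iota D\psi-2\nabla\psi$. Hence

$$\mathcal L\Phi=2\mu D\Phi-4\mu^2(\nabla\psi+\iota D\psi)-\mu'\iota\psi.$$

Finally, substitute $\nabla\psi=\Phi+\mu\iota\psi$ and $D\psi=\operatorname{tr}\Phi-n\mu\psi$. The coefficient of $\iota\psi$ becomes $4(n-1)\mu^3-\mu'=0$. ∎

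The next theorem is the main estimate. In it, $f$ is the function of Proposition 1.1.

**Theorem 2.1.** *Let $a>0$ and $0<s<T$. For every smooth compactly supported spinor given at time $s$, there is a smooth solution $\psi$ of (2.3) on $M\times[s,T]$ with this initial value such that, for all $t\in[s,T]$,*

$$\int_Me^{-af}|\psi|^2dV_t\le C\int_Me^{-af}|\psi|^2dV_s, \tag{2.5}$$

$$\int_Me^{-af}|\Phi|^2dV_t\le C\int_Me^{-af}|\Phi|^2dV_s. \tag{2.6}$$

*The constant $C$ depends only on $n$, $a$, $K$, $|\mu_0|$ and $T$.*

*Proof.* All constants below depend only on the listed quantities.

Solve the linear parabolic system (2.3), with zero boundary values, on a smooth relatively compact domain containing the support of the data. Let $\zeta=e^{-af/2}$. By (1.6) and $R\ge-K$,

$$\partial_t\zeta^2-R\zeta^2\le(K+a^2)\zeta^2.$$

Since $\partial_tdV_t=-R\,dV_t$ and $|D\psi|\le\sqrt n|\nabla\psi|$, integration by parts gives

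$$\begin{aligned}\frac d{dt}\int\zeta^2|\psi|^2&\le\int\zeta^2\Big[(K+a^2)|\psi|^2-2|\nabla\psi|^2+\big(2a+4\sqrt n|\mu_0|\big)|\psi||\nabla\psi|\Big]\\&\le C\int\zeta^2|\psi|^2-\int\zeta^2|\nabla\psi|^2.\end{aligned}$$

Let the domains exhaust $M$. By local parabolic estimates, a subsequence of the solutions converges smoothly on compact subsets of $M\times[s,T]$. By Gronwall's inequality and Fatou's lemma, the limit satisfies (2.5), and $e^{-af}|\nabla\psi|^2$ is integrable in space-time. Hence

$$\int_s^T\!\!\int_Me^{-af}|\Phi|^2dV_t\,dt<\infty. \tag{2.7}$$

Now choose a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,0]$, $\eta=0$ on $[1,\infty)$ and $|\eta'|\le2$. Put

$$\phi(r)=e^{-ar/2}\eta(r-L),\qquad\zeta=\phi(f).$$

By (1.3) and Lemma 1.1, $\zeta$ is Lipschitz with compact support in $M\times[s,T]$. The operator $D$ is formally self-adjoint, and

$$\langle D\Phi,D(\zeta^2\Phi)\rangle=|D(\zeta\Phi)|^2-|\nabla\zeta|^2|\Phi|^2.$$

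Therefore, for almost every $t$,

$$\begin{aligned}\frac d{dt}\int\zeta^2|\Phi|^2={}&\int\Big(\partial_t\zeta^2+2|\nabla\zeta|^2-\frac R2\zeta^2\Big)|\Phi|^2\\&-2\int|D(\zeta\Phi)|^2+2\int\zeta^2\langle\mathcal L\Phi,\Phi\rangle.\end{aligned} \tag{2.8}$$

By (1.6), the scalar curvature drops out of the first integral:

$$\partial_t\zeta^2+2|\nabla\zeta|^2-\frac R2\zeta^2\le\frac K2\zeta^2+6\phi'(f)^2.$$

By (2.4) and $\zeta|D\Phi|\le|D(\zeta\Phi)|+|\nabla\zeta||\Phi|$,

$$2\zeta^2\langle\mathcal L\Phi,\Phi\rangle\le2|D(\zeta\Phi)|^2+C\big(\zeta^2+\phi'(f)^2\big)|\Phi|^2.$$

Also $\phi'(f)^2\le\frac{a^2}2\zeta^2+8e^{-af}\mathbf 1_{\{f\ge L\}}$. Substituting these bounds into (2.8) gives

$$\frac d{dt}\int\zeta^2|\Phi|^2\le C\int\zeta^2|\Phi|^2+C\int_{\{f\ge L\}}e^{-af}|\Phi|^2.$$

By (2.7), the time integral of the last term tends to zero as $L\to\infty$. Gronwall's inequality and monotone convergence now give (2.6). ∎

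## §3 Strong uniqueness

We begin with a statement which covers smooth and singular initial data together.

**Theorem 3.1.** *Let $g(t)$, $0<t\le T$, be a Ricci flow of complete metrics on a connected spin manifold $M^n$, with $R\ge-K$. Suppose that on a connected open set $U$ the flow extends smoothly to a metric $g_0$ at $t=0$. Suppose that, for the spin structure induced from $M$, there is a nonzero spinor $\psi_0$ on $(U,g_0)$ with*

$$\nabla_X\psi_0=\mu_0X\cdot\psi_0,\qquad\mu_0\in\sqrt{-1}\,\mathbb R.$$

*Fix $o\in U$ and put $\delta(x)=\liminf_{t\to0}d_{g(t)}(o,x)$. Assume that there are $a>0$ and functions $\chi_j\in C_c^\infty(U)$, with $0\le\chi_j\le1$ and all equal to $1$ on a fixed neighborhood of $o$, such that*

$$\int_Ue^{-a\delta}|\psi_0|^2dV_0<\infty,\qquad\lim_{j\to\infty}\int_Ue^{-a\delta}|\nabla\chi_j|^2|\psi_0|^2dV_0=0. \tag{3.1}$$

*Then every $g(t)$ has a nonzero Killing spinor with constant $\mu(t)$, and*

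$$\mathrm{Ric}(g(t))=4(n-1)\mu(t)^2g(t). \tag{3.2}$$

*Proof.* Assumptions (i)-(iii) of §1 hold. Over $U$, the identification of spinor bundles extends smoothly to $t=0$.

Fix $j$ and regard $\chi_j\psi_0$ as a spinor at time $s$. As $s\to0$, the corresponding $\Phi$ converges uniformly to $d\chi_j\otimes\psi_0$, with support in a fixed compact set. By (1.3) and Fatou's lemma for bounded functions,

$$\limsup_{s\to0}\int e^{-af}|\Phi|^2dV_s\le e^{aC_1}\int_Ue^{-a\delta}|\nabla\chi_j|^2|\psi_0|^2dV_0.$$

In the same way,

$$\limsup_{s\to0}\int e^{-af}|\chi_j\psi_0|^2dV_s\le e^{aC_1}\int_Ue^{-a\delta}|\psi_0|^2dV_0.$$

Choose $s_j\to0$ sufficiently fast, and let $\psi_j$ be the solution in Theorem 2.1 with value $\chi_j\psi_0$ at time $s_j$. By (2.5), (2.6) and (3.1),

$$\sup_{s_j\le t\le T}\int e^{-af}|\psi_j|^2dV_t\le C,\qquad\sup_{s_j\le t\le T}\int e^{-af}|\Phi_j|^2dV_t\to0. \tag{3.3}$$

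By local parabolic estimates, a subsequence converges smoothly on compact subsets of $M\times(0,T]$. The limit $\psi$ solves (2.3) and has $\Phi=0$.

Next we show that $\psi$ is not zero. A Killing spinor is parallel for the connection $\nabla_X-\mu X\cdot$, so on a connected manifold it vanishes either everywhere or nowhere. In particular, $\psi_0(o)\ne0$.

Let $\xi=\chi\psi_0$, where $\chi\ge0$ is a nonzero smooth function with compact support in the neighborhood where all $\chi_j=1$. Then

$$\frac d{dt}\int\langle\psi_j,\xi\rangle dV_t=\int\langle\psi_j,\Delta\xi+2\bar\mu D\xi-R\xi\rangle dV_t.$$

On the support of $\xi$ the flow is smooth up to $t=0$, and $f$ is bounded by (1.3). By (3.3), the right side is therefore bounded independently of $j$ and $t$. Integrating from $s_j$ and passing to the limit,

$$\int\langle\psi,\xi\rangle dV_t\ge\int\chi|\psi_0|^2dV_0-Ct.$$

So $\psi(\cdot,t)\not\equiv0$ for small $t$.

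Since $\Phi=0$, we have $\Delta\psi=-n\mu^2\psi$ and $D\psi=-n\mu\psi$. Thus (2.3) reduces to $\partial_t\psi=-3n\mu^2\psi$, and $\psi$ vanishes nowhere on $M\times(0,T]$.

Differentiating the Killing equation gives $\Omega_{ji}\psi=\mu^2(e_ie_j-e_je_i)\psi$. By (2.1),

$$\big(R_{ij}-4(n-1)\mu^2\delta_{ij}\big)e_j\psi=0.$$

Since $\mu^2$ is real and Clifford multiplication by a nonzero real vector is invertible, (3.2) follows. ∎

We can now prove the result stated in the introduction.

**Theorem 3.2.** *Let $(M^n,g_0)$ be complete. Suppose that its universal cover is spin and has a nonzero spinor with $\nabla_X\psi_0=\mu_0X\cdot\psi_0$, where $\mu_0$ is zero or imaginary. Then every complete solution of (0.1) is*

$$g(t)=\big(1-8(n-1)\mu_0^2t\big)g_0.$$

*In particular, $g(t)=g_0$ if $g_0$ is Ricci flat and Kähler, or has holonomy in $G_2$ or $\mathrm{Spin}(7)$.*

*Proof.* The lift of $g(t)$ to the universal cover is a complete solution, so we may assume that $M$ is simply connected. The scalar curvature of $g_0$ is the constant $-K=4n(n-1)\mu_0^2\le0$. By [C, Corollary 2.3], every complete solution with $R\ge-K$ initially has $R\ge-K$ at all times.

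We apply Theorem 3.1 with $U=M$. Since $g_0$ is complete, the first part of the proof of Lemma 1.1 also works at $t_0=0$, so $\delta=d_{g_0}(o,\cdot)$. The Killing equation gives $|\psi_0|\le Ce^{|\mu_0|\delta}$. By Bishop's theorem, the volume of $g_0$-balls grows at most exponentially. Hence the first condition in (3.1) holds for large $a$.

Choose $\chi_j$ equal to $1$ on $B_{g_0}(o,j)$, with $|\nabla\chi_j|\le1$. The second condition then follows from the first. By (3.2), $\partial_tg=-8(n-1)\mu^2g$, and integration gives the formula for $g(t)$.

For the last assertion, the universal cover has holonomy in $SU(n/2)$, $G_2$ or $\mathrm{Spin}(7)$. Each of these groups lifts to $\mathrm{Spin}(n)$ and fixes a nonzero spinor [W1]. So the cover is spin and has a parallel spinor. ∎

**Remarks.**

(a) The curvature of $g_0$ in Theorem 3.2 can indeed be unbounded. In the Gibbons-Hawking metrics with infinitely many centers [A-K-L], take pairs of centers whose separations tend to zero. These simply connected Calabi-Yau surfaces contain minimal spheres of arbitrarily small area, so their curvature is unbounded by the Gauss equation. For $\mu_0\ne0$, examples are given by $dr^2+e^{2r}g_N$, where $N$ is complete, nonflat and has a parallel spinor [B].

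(b) Completeness at positive times cannot be dropped. Topping's contracting cusp [T2] is a non-homothetic, incomplete solution starting from a complete hyperbolic surface.

Finally, let $X$ be the metric cone over a closed connected Riemannian manifold of dimension $n-1\ge2$, and let $X^*$ be the complement of the vertex. We say that a Ricci flow of complete metrics $g(t)$, $0<t\le T$, on a connected manifold $M$ *comes out of* $X$ if $X^*$ is identified with an open subset of $M$ so that:

- on $X^*$, the flow extends smoothly to the cone metric at $t=0$;
- $d_{g(t)}(x,y)\to d_X(x,y)$ as $t\to0$, for all $x,y\in X^*$.

**Theorem 3.3.** *Suppose that a Ricci flow with scalar curvature bounded below, on a spin manifold $M$, comes out of $X$. If $X^*$ has a nonzero parallel spinor for the induced spin structure, then $X=\mathbb R^n$ and the flow is the constant Euclidean one.*

*Proof.* Apply Theorem 3.1 with $U=X^*$, $\mu_0=0$ and $a=1$. Here $|\psi_0|$ is constant and $\delta=d_X(o,\cdot)$, so the first condition in (3.1) holds.

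Let $r$ be the distance from the vertex. Choose $\chi_j$ to rise from $0$ to $1$ on $\{1/j\le r\le2/j\}$, with gradient $O(j)$, and to return to $0$ on $\{j\le r\le2j\}$, with gradient $O(1/j)$. The second integral in (3.1) is $O(j^{2-n})+O(j^{n-2}e^{-j})$, which tends to zero.

Thus $g(t)$ is Ricci flat, and so equals a fixed complete metric $g$. We have $d_g=d_X$ on $X^*$. By completeness, the inclusion of $X^*$ extends to an isometry of $X$ onto a closed subset $X^*\cup\{p\}$ of $M$. The set $X^*$ is then open and closed in the connected set $M\setminus\{p\}$, so $X$ is isometric to $M$. A cone is isometric to its tangent cone at the vertex, which here is $T_pM=\mathbb R^n$. ∎

**Remark 3.1.** If the link of $X$ is simply connected, as for the conifold, the spin structure on $X^*$ is unique, and the only topological assumption is that $M$ is spin. Some assumption of this kind is necessary. For $k\ge3$, the expanding solitons of Feldman, Ilmanen and Knopf [F-I-K] on $\mathcal O(-k)\to\mathbb{CP}^1$ include one with positive scalar curvature which comes out of the flat cone $\mathbb C^2/\mathbb Z_k$. This cone is isometric to a hyperkähler cone, but the spin structure carrying its parallel spinors does not extend over $\mathcal O(-k)$.
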